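\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\ga}{\gamma_{\mathrm a}}
\newcommand{\gr}{\gamma_{\mathrm r}}
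\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title[Ergodicity for the undamped Camassa--Holm equation]{Unique ergodicity and stationary scaling for the stochastically forced Camassa--Holm equation without damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60H15; Secondary 35Q35, 37L40, 37A25}
\keywords{Camassa--Holm equation, wave breaking, dissipative solutions, invariant measures, mixing, generalized coupling}

\begin{document}

\begin{abstract}
We consider the periodic Camassa--Holm equation with an additive white-in-time force and with no viscosity, damping, or stabilizing noise. Solutions are continued through wave breaking as dissipative solutions. The force is regular in space and acts on all nonzero Fourier modes. For every period, every value of the conserved mean, and every forcing amplitude $\eta>0$, we prove that there is exactly one invariant measure in $H^1$. The law of the solution converges to it uniformly over all initial data. In the stationary regime, wave breaking removes energy at the rate at which the noise supplies it. At zero mean the invariant measures are exact dilations of one another, with amplitude $\eta^{2/3}$. The proof uses an energy bound independent of the initial state, a hyperbolic characteristic that carries the memory of a stationary solution, and a coupling in a Lagrangian distance.
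\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background and motivation}
The Camassa--Holm equation \cite{CH} is a shallow-water model and a basic example of a Hamiltonian transport equation. Its smooth solutions conserve the $H^1$ norm. An additive white-in-time force supplies energy at a constant mean rate, so a statistically steady state requires an energy sink. For additive noise, local well-posedness is proved in \cite{CGG} and wave breaking is studied in \cite{SSZ}. Global dissipative solutions with transport noise are constructed in \cite{GHKP}.

The available long-time theories rely on a mechanism that keeps the solution smooth. Alonso-Or\'an, Pang, and Tang \cite{APT} combine damping, diffusion, and noise. Luo, Yin, and Zheng \cite{LYZ} use linear multiplicative noise and a sign condition on the momentum. The starting point of the present paper is the work of Chen and Gao \cite{CG}. For a class of equations that includes Camassa--Holm, they supplement an additive force of amplitude $\eta$ with a strong radial It\^o noise, which they regard as an idealized stabilizer. They obtain invariant measures of size $\eta$ and a Cauchy limit law as $\eta\downarrow0$. The nonlinearity disappears in that limit, and uniqueness at fixed $\eta$ is not established. This leaves the question of whether the equation has a stationary regime of its own, and whether that regime is unique.

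For the inviscid Burgers equation, E, Khanin, Mazel, and Sinai \cite{EKMS} proved that shocks alone balance the force and produce a unique invariant measure for each value of the mean; see also \cite{BK,DV}. Those arguments rest on a variational formula or on the $L^1$ contraction. Neither tool is available for Camassa--Holm, whose singularities occur in the slope and feed back through a nonlocal pressure. We show that the same conclusion nevertheless holds, with wave breaking as the only energy sink. To our knowledge, even the existence of an invariant measure was not known in this setting.

\subsection{The stochastic model and its geometric input}
Let $\T=\R/L\Z$ with $L>0$, and let $G$ be the Green function of $1-\partial_x^2$. We study
\begin{equation}\label{eq:main}
\dd u+F(u)\dd t=\eta\dd W,\qquad
F(u)=uu_x+P_x,\qquad P=G*\bigl(u^2+\tfrac12u_x^2\bigr).
\end{equation}
The mean $\bar u$ is conserved, and $H_{\bar u}$ denotes the set of functions in $H^1(\T)$ with that mean. The following assumption is in force throughout.

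\begin{assumption}[Noise]\label{ass:noise}
Let $(e_j)_{j\ge1}$ be the real trigonometric basis of $H_0$, orthonormal in $H^1$ and ordered by frequency. We take $W=\sum_jb_jW_je_j$, with independent two-sided Brownian motions $W_j$, where $b_j\ne0$ for all $j$ and $\sum_jj^8b_j^2<\infty$. We put $q_W=\sum_jb_j^2$.
\end{assumption}

Thus $W$ has continuous paths in $H^5\subset C^4$. The coefficients may decay arbitrarily fast.

The geometric input is a linear structure along characteristics. Let $f^2$ be the Jacobian of the Lagrangian flow and let $g=u_xf$. Without the force,
\[
\dot f=\tfrac12g,\qquad \dot g=(u^2-P)f.
\]
The slope of a particle reaches $-\infty$ when $f$ vanishes. In a dissipative solution the particle and its energy $g^2$ are then removed, as in Bressan--Constantin \cite{BC} and Holden--Raynaud \cite{HR}. For the unforced equation on the line, see \cite{Jamroz,Grunert} for the uniqueness of dissipative solutions in Eulerian variables. The square root of the Jacobian was used by Lenells \cite{Lenells} for the Hunter--Saxton equation and by Lee \cite{Lee} for conservative Camassa--Holm solutions.

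\subsection{Analytical strategy}
We begin by making the local breaking criterion of Brandolese \cite{Brandolese} quantitative. A large solution loses a fixed fraction of its energy in one turnover time. This gives a bound independent of the initial state. The noise then forces each particle to break with an exponential tail in time, which yields compactness in $H^1$ and an invariant measure.

Next we describe a stationary solution. Almost all of the fluid comes from an exponentially small neighborhood of one hyperbolic characteristic. This is the analogue of the global minimizer in \cite{EKMS}, and shrinking sets of surviving trajectories play the same role as in \cite{BK}. Absence of conjugate points takes the place of minimality. It follows that the slope angle is absolutely continuous in a suitable parametrization, including at the breaking points.

To compare two solutions we minimize a Lagrangian distance over relabelings, in the spirit of \cite{GHR}. This distance may grow exponentially. However, a small perturbation of a stationary solution evolves into a part that ranges over a compact set, plus a remainder carried by the few surviving particles. A small smooth change of the noise removes the first part, and the remainder is exponentially small with high probability. Related decompositions are used for damped dispersive equations in \cite{CXZ}. We conclude with a generalized coupling \cite{HMS,KS} and the lower-bound technique of \cite{LS}.

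\subsection{Main results and organization}
Write $\cP_t$ for the transition semigroup of \eqref{eq:main} and $d_{\mathrm{BL}}$ for the bounded--Lipschitz distance associated with the $H^1$ norm. The following statements hold for all $L>0$, $\bar u\in\R$, and $\eta>0$.

\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \emph{Global solutions and a universal bound.}
Dissipative solutions define a Markov process on $H_{\bar u}$ (Theorem~\ref{thm:wp}). By Theorem~\ref{thm:bound}, every solution satisfies
\[
\|u(t)\|_{H^1}\le C\Bigl(|\bar u|+t^{-1}+\eta\sup_{0\le r\le t}\|W(r)\|_{C^2}\Bigr).
\]

\item \emph{Unique ergodicity and uniform mixing.}
Our main result, Theorem~\ref{thm:mixing}, states that there is exactly one invariant probability $\mu_{\eta,\bar u}$ on $H_{\bar u}$, and that
\begin{equation}\label{eq:mixing}
\lim_{t\to\infty}\ \sup_{u_0\in H_{\bar u}}
d_{\mathrm{BL}}\bigl(\cP_t(u_0,\cdot),\mu_{\eta,\bar u}\bigr)=0.
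\end{equation}

\item \emph{Energy balance and the stationary scale.}
The stationary solution loses energy through breaking at the mean rate $\eta^2q_W$ (Theorem~\ref{thm:invariant}). At zero mean, the law of $\eta^{-2/3}u$ does not depend on $\eta$, and its $H^1$ norm exceeds $R$ with probability at most $Ce^{-cR^3}$ (Corollary~\ref{cor:scaling}). Both the scale and the tails therefore differ from those produced by radial stabilization.

\item \emph{Structure of the stationary flow.}
The stationary solution has one repelling characteristic, with a positive expansion rate, and one attracting characteristic. Every characteristic that does not start on the first merges with the second in finite time (Theorem~\ref{thm:structure}).
\end{enumerate}

We do not obtain a rate in \eqref{eq:mixing}, and the proof of uniqueness uses all Fourier modes of the noise.

Section~\ref{sec:wp} contains the pathwise theory. Section~\ref{sec:invariant} constructs invariant measures, and Section~\ref{sec:structure} describes the corresponding stationary solutions. Uniqueness and mixing are proved in Section~\ref{sec:mixing}.

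\section{Well-posedness}\label{sec:wp}
This section is deterministic, and its constants $c,C$ depend only on $L$. For $K\ge2$ we write $K^C$ for a fixed power of $K$, which may change from line to line.

\subsection{Phase spaces and solution concept}
A \emph{splitting} of a force $\partial_tw+k$ is a pair $(w,k)$, continuous in time with values in $C^4(\T)\times C^3(\T)$, such that $w$ has constant mean and $k$ has mean zero. We solve
\begin{equation}\label{eq:v}
\partial_tv+F(u)=k,\qquad u=v+w.
\end{equation}
One splitting for \eqref{eq:main} is $(\eta W,0)$.

A \emph{configuration} is a triple $X=(y,V,z)$ of functions of a label $\xi$. Here $y-L\xi$ and $V$ are continuous and $1$-periodic, and $z=(f,g)\in L^2(\R/\Z;\R^2)$. Almost every label is required to be either \emph{alive} ($f>0$) or \emph{dead} ($z=0$). A \emph{state} is a configuration with $y,V$ absolutely continuous and
\begin{equation}\label{eq:constraint}
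y_\xi=f^2,\qquad V_\xi=fg.
\end{equation}
A state represents a unique $v\in H^1$ through $v\circ y=V$. We have $v_x\circ y=g/f$ on alive labels, and $\|v\|_{H^1}^2=\int_0^1(V^2f^2+g^2)\dd\xi$. If $\sigma$ is nondecreasing and absolutely continuous, with $\sigma(\xi+1)=\sigma(\xi)+1$, the relabeled state is
$X\circ\sigma=(y\circ\sigma,V\circ\sigma,\sqrt{\sigma'}\,z\circ\sigma)$.
The states representing $v$ are exactly the relabelings of the canonical state $(L\xi,v(L\xi),\sqrt L\,(1,v_x(L\xi)))$.

We write
\[
z=\sqrt m\,\ee(\alpha),\qquad \ee(\alpha)=(\sin\alpha,-\cos\alpha),\qquad \alpha\in[0,\pi],
\]
so that the slope is $p=g/f=-\cot\alpha$. Define
\[
D(X_1,X_2)=\|y_1-y_2\|_\infty+\|V_1-V_2\|_\infty+\int_0^1(|z_1|+|z_2|)|z_1-z_2|\dd\xi .
\]
This is equivalent to the $L^\infty\times L^\infty\times L^1$ distance in the variables $(y,V,|z|z)$. We shall use
\begin{equation}\label{eq:polar}
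|m_1-m_2|+m_2|\alpha_1-\alpha_2|\le C(|z_1|+|z_2|)|z_1-z_2|,
\end{equation}
which holds for any choice of $\alpha_1\in[0,\pi]$ when $z_1=0$. Let $d(v_1,v_2)$ be the infimum of $D$ over states representing $v_1$ and $v_2$. It is upper semicontinuous on $H^1\times H^1$. If $\|v_i\|_{H^1}\le K$, then
\begin{equation}\label{eq:d}
\begin{gathered}
d\le K^C\|v_1-v_2\|_{H^1},\qquad
\|v_1-v_2\|_\infty\le K^Cd^{1/2},\\
\bigl|\|v_1\|_{H^1}^2-\|v_2\|_{H^1}^2\bigr|\le K^Cd .
\end{gathered}
\end{equation}
In particular, convergence in $d$ to a fixed limit implies convergence in $H^1$.

In the Lagrangian formulas below, $G(x)=\cosh(x-L/2)/(2\sinh(L/2))$ for all real $x$, and $w,k$ and their derivatives are evaluated at $y$. For a configuration put
\begin{gather*}
U=V+w,\qquad \Pi=U^2f^2+\tfrac12(g+w_xf)^2,\\
(P,Q)(\xi)=\int_{\xi-1}^\xi(G,G')\bigl(y(\xi)-y(\xi')\bigr)\Pi(\xi')\dd\xi',\\
\Theta=U^2-P-Uw_{xx}-\tfrac12w_x^2+k_x,\qquad
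A=\begin{pmatrix}w_x/2&1/2\\ \Theta&-w_x/2\end{pmatrix}.
\end{gather*}
When $y$ is absolutely continuous,
\begin{equation}\label{eq:PQ}
P_\xi=Qy_\xi,\qquad Q_\xi=Py_\xi-\Pi .
\end{equation}
For a state, $P$ and $Q$ are the Eulerian pressure and its derivative, evaluated at $y$.

\begin{definition}[Dissipative solution]\label{def:solution}
A Lagrangian solution is a family of states satisfying
\begin{equation}\label{eq:lagrange}
\dot y=U,\qquad \dot V=-Q-Uw_x+k,\qquad \dot z=Az,
\end{equation}
where the last equation is \emph{stopped}: $z(t,\xi)=0$ from the first zero $\tau(\xi)$ of $f(\cdot,\xi)$ onward. If these states represent $v(t)$, we call $u=v+w$ a dissipative solution.
\end{definition}

Write $\mathscr F(X)=(U,-Q-Uw_x+k,A)$. A configuration is \emph{$K$-bounded} if $\|V\|_\infty$, $\int m$, $\|w\|_{C^4}$, and $\|k\|_{C^3}$ are at most $K$, and $|y(\xi)-y(\xi')|\le L+2$ for $|\xi-\xi'|\le1$. For such configurations the definitions give
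\begin{equation}\label{eq:lip}
\|\mathscr F(X_1)-\mathscr F(X_2)\|_\infty\le K^CD(X_1,X_2).
\end{equation}
For states, \eqref{eq:constraint} and \eqref{eq:PQ} give in addition
\begin{equation}\label{eq:lipW}
\|A(X_1)-A(X_2)\|_{W^{1,1}}\le K^CD(X_1,X_2).
\end{equation}

\subsection{Stability and existence}
Many particles may die at the same instant, so the Lipschitz estimate has to be integrated in time. We state it for approximate solutions. A \emph{$K$-bounded path} is a family of $K$-bounded configurations in which $y,V$ are Lipschitz in time and $z$ solves a stopped equation $\dot z=\widetilde Az$, with $|\widetilde A|\le K$ and upper right entry $\widetilde A_{12}\ge1/4$. Its \emph{residual} is
$\mathcal R=\int\|(\dot y,\dot V,\widetilde A)-\mathscr F(X)\|_\infty\dd t$.

\begin{lemma}[Integrated stability]\label{lem:stability}
Two $K$-bounded paths on $[0,T]$ with the same splitting satisfy
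\[
\int_0^TD(X_1,X_2)\dd t\le e^{K^C(1+T)}\bigl(D(X_1(0),X_2(0))+\mathcal R_1+\mathcal R_2\bigr).
\]
\end{lemma}
\begin{proof}
Let $\tau\le c/K$ and fix a label. Put $\varrho=|z_1(0)|+|z_2(0)|$ and $\Delta=\int_0^\tau|\widetilde A^{(1)}-\widetilde A^{(2)}|\dd t$. Let $\Delta'$ be the same integral for the upper right entries. We claim that
\begin{equation}\label{eq:label}
\int_0^\tau(|z_1|+|z_2|)|z_1-z_2|\dd t
\le C\varrho|z_1(0)-z_2(0)|+C\varrho^2(K\tau\Delta+\Delta').
\end{equation}
This is clear if one particle is dead initially. Gronwall's lemma bounds the contribution of the times when both are alive. Suppose that the first particle dies first, at time $\tau_1<\tau$. The angles obey
\begin{equation}\label{eq:angle}
\dot\alpha=-\widetilde A_{12}\cos^2\alpha+(\widetilde A_{11}-\widetilde A_{22})\sin\alpha\cos\alpha+\widetilde A_{21}\sin^2\alpha .
\end{equation}
Hence $\alpha_1\le CK\tau$ on $[0,\tau_1]$. Subtracting the two equations gives
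\[
\alpha_2(\tau_1)\le C\bigl(|\alpha_1(0)-\alpha_2(0)|+K\tau\Delta+\Delta'\bigr).
\]
We have $\dot\alpha_2\le-1/8$ while $\alpha_2\le c/K$, and $\tau\le c/K$. So the second particle stays alive in $[\tau_1,\tau]$ for a time at most $8\alpha_2(\tau_1)$. During that time the integrand is at most $C\varrho^2$. Now \eqref{eq:polar} proves \eqref{eq:label}.

By \eqref{eq:lip}, $\Delta\le K^C\int_0^\tau D+\mathcal R_1+\mathcal R_2$, whereas $\Delta'\le\mathcal R_1+\mathcal R_2$. Integrate \eqref{eq:label} in $\xi$ and add the estimates for $y$ and $V$. For $\tau=K^{-C}$, absorption gives $\int_0^\tau D\le K^C(D(0)+\mathcal R_1+\mathcal R_2)$. Restart at a time in $[\tau/2,\tau]$ where $D$ does not exceed its average over that interval, and iterate.
\end{proof}

The same estimate constructs the solution.

\begin{theorem}[Global well-posedness]\label{thm:wp}
For every splitting on $[0,T]$ and every $u_0\in H^1$ there is a unique dissipative solution. It solves \eqref{eq:v}, conserves the mean, and is unchanged if restarted at an intermediate time. It depends only on $u_0$ and the total force $\partial_tw+k$. The map $(u_0,w,k)\mapsto u$ is continuous into $C([0,T]\times\T)\cap L^1(0,T;H^1)$. Moreover,
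\begin{equation}\label{eq:energy}
\|v(t)\|_{H^1}^2+\mathscr D(t)=\|v(0)\|_{H^1}^2+2\int_0^t\bigl(\ip{F(u)}{w}_{H^1}+\ip{k}{v}_{H^1}\bigr)\dd r,
\end{equation}
where $\mathscr D(t)=\int_{\{0<\tau(\xi)\le t\}}|z(\tau(\xi)-,\xi)|^2\dd\xi$ is the energy lost by breaking and
\[
2\ip{F(u)}{w}_{H^1}=-\int_\T\bigl[(3u^2+u_x^2)w_x+2uu_xw_{xx}\bigr]\dd x .
\]
\end{theorem}
\begin{proof}
Start from a state $X(0)$ and set $X^0\equiv X(0)$. Define $X^{n+1}$ by solving \eqref{eq:lagrange} with coefficients $\mathscr F(X^n)$. On a short interval, whose length depends only on $\|v(0)\|_{H^1}$ and the size of the splitting, the iterates are uniformly bounded. By \eqref{eq:PQ} and induction, $|y^n_\xi|+|V^n_\xi|\le4|z(0,\xi)|^2$. By \eqref{eq:lip} and \eqref{eq:label} with $\Delta'=0$, the iteration contracts in $\int D\dd t$. Its limit solves \eqref{eq:lagrange}, with $y,V$ absolutely continuous in $\xi$. The quantities $a=y_\xi-f^2$ and $b=V_\xi-fg$ do not jump at $\tau(\xi)$, and \eqref{eq:PQ} gives
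\[
\dot a=w_xa+b,\qquad \dot b=(k_x-P-w_x^2-Uw_{xx})a-w_xb .
\]
Thus \eqref{eq:constraint} persists.

Differentiating $\int\varphi(y)Vf^2\dd\xi$ for a test function $\varphi$ gives \eqref{eq:v}. Differentiating $V^2f^2+g^2$ on alive labels and integrating in $\xi$ gives the energy rate
\[
\int_\T\bigl[2\Theta v_x-w_xv_x^2+2v(k-P_x-uw_x)+v^2u_x\bigr]\dd x .
\]
After integration by parts this is the rate in \eqref{eq:energy}, and the jumps give $\mathscr D$. The rate is at most quadratic in $\|v\|_{H^1}$, so the solution is global.

Lemma~\ref{lem:stability} and \eqref{eq:d} give uniqueness for each initial state, and continuous dependence; a change of splitting is treated as a residual. The system commutes with relabeling. Hence $u$ does not depend on the initial state chosen to represent $v(0)$, and the restart property follows. Finally, if $(w,k)$ is replaced by $(w+\theta,k-\theta_t)$, the substitution $(V,g)\mapsto(V-\theta(y),g-\theta_x(y)f)$ maps solutions to solutions and preserves $y$, $f$, and $u$.
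\end{proof}

The class of solutions is invariant under
\begin{equation}\label{eq:scaling}
(u,w,k)(t)\longmapsto(\lambda u,\lambda w,\lambda^2k)(\lambda t),\qquad\lambda>0 .
\end{equation}

Restarting at time $s$ defines continuous monotone surjections $Y_{s,t}:\T\to\T$ of degree one, with $y(t,\xi)=Y_{s,t}y(s,\xi)$ and $Y_{r,t}Y_{s,r}=Y_{s,t}$. Their trajectories are the \emph{characteristics}. We also regard $A$ as a function of $(t,x)$. Along the characteristic issued from $(s,x)$, let $M_{s,t}(x)\in SL_2(\R)$ be the propagator of $\dot z=Az$. Let $\Phi^x_{s,t}:\R\to\R$ be the flow of the angle equation \eqref{eq:angle} with $\widetilde A=A$. Neither is stopped. Angles cross multiples of $\pi$ only downward, so a particle with initial angle $\alpha$ is alive at time $t$ exactly when $\Phi^x_{s,t}(\alpha)>0$. Set
\[
\Sigma_{s,t}=\{x\in\T:\Phi^x_{s,t}(\pi)\ge0\}.
\]
This compact set does not depend on the splitting. It contains the starting point of each particle alive at time $t$, and is therefore nonempty. By monotonicity of the angle flow,
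\begin{equation}\label{eq:nested}
Y_{s,r}\Sigma_{s,t}\subset\Sigma_{r,r'}\qquad(s\le r\le r'\le t).
\end{equation}
The slope of any solution of $\dot z=Az$ satisfies the Riccati equation
\begin{equation}\label{eq:riccati}
\dot p=-\tfrac12p^2-w_xp+\Theta\le-\tfrac14p^2+w_x^2+\Theta .
\end{equation}
If $w_x^2+\Theta\le CK^2$, comparison shows that
\begin{equation}\label{eq:slopes}
\begin{aligned}
p(t)&\le CK&&\text{if $p$ is finite on $(t-1,t]$},\\
p(t)&\ge-CK&&\text{if $p$ is finite on $[t,t+1)$}.
\end{aligned}
\end{equation}

\subsection{Wave breaking and the universal bound}
We first check that the breaking criterion of \cite{Brandolese} tolerates a small force.

\begin{lemma}[Breaking criterion]\label{lem:breaking}
For every $\varsigma\in(0,1)$ there is $\delta>0$ with the following property. Suppose that $k=0$, $\|w\|_{C^2}\le\delta$, and $\|v\|_{H^1}\le2$ on $[0,4/\varsigma]$. Along any characteristic, a solution of \eqref{eq:riccati} with $p(0)\le-|V(0)|-\varsigma$ reaches $-\infty$ by time $4/\varsigma$.
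\end{lemma}
\begin{proof}
Since $u^2+\frac12u_x^2\ge\frac12u^2+|uu_x|$,
\[
(P\pm P_x)(x)=\int_0^\infty e^{-r}\bigl(u^2+\tfrac12u_x^2\bigr)(x\pm r)\dd r\ge\tfrac12u(x)^2 .
\]
Thus $a_\pm=-p\pm V$ satisfy $\dot a_\pm\ge\frac12a_+a_--C\delta(1+|p|)$. While $a_\pm\ge\varsigma$, the right side is at least $\frac14a_+a_-$ for small $\delta$. Hence $a=\min(a_+,a_-)$ satisfies $\dot a\ge a^2/4$ and $a(0)\ge\varsigma$.
\end{proof}

A function that is large compared with its mean meets this criterion on a set carrying a fixed share of its energy. This gives the basic dissipative estimate.

\begin{theorem}[Universal bound]\label{thm:bound}
Let $k=0$ and $\omega=|\bar u|+\sup_{[0,t]}\|w\|_{C^2}$. Every dissipative solution satisfies
\[
\|u(t)\|_{H^1}\le C\bigl(\omega+\min\{\|u_0\|_{H^1},t^{-1}\}\bigr),\qquad
u_x(t)\le C(\omega+t^{-1}).
\]
\end{theorem}
\begin{proof}
Add a constant to $w$ so that $v$ has mean zero. We claim that there are $T_0,\delta,c_1>0$ such that, if $\|v(0)\|_{H^1}\le1$ and $\sup\|w\|_{C^2}\le\delta$, then
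\begin{equation}\label{eq:loss}
\sup_{[0,T_0]}\|v\|_{H^1}\le2,\qquad \|v(T_0)\|_{H^1}\le1-c_1 .
\end{equation}
We choose $\delta$ after $T_0$. By \eqref{eq:energy}, the force adds at most $CT_0\delta$ to the energy. This proves the first bound, and also the second if $\|v(1)\|_{H^1}\le1/2$. Assume from now on that $\|v(1)\|_{H^1}>1/2$.

\emph{Step 1: energy on the breaking set.}
At time $1$ put
\[
S=\{v_x<-|v|-\varsigma\},\qquad E_S=\int_Sv_x^2\dd x,\qquad r=(-v_x-|v|)_+ .
\]
Then $\int r\le C(\varsigma+E_S^{1/2})$. We have $v_x\ge-|v|-r$, and $v$ has a zero. Gronwall's lemma, applied to $v_-$ to the right of this zero and to $v_+$ to its left, gives $\|v\|_\infty\le e^L\int r$. Hence $\int|v_x|=2\int(v_x)_-\le C\int r$. By \eqref{eq:slopes}, $|v_x|\le C$ outside $S$. Therefore
\[
\tfrac14\le\|v(1)\|_{H^1}^2\le E_S+C(\varsigma+E_S^{1/2}).
\]
For a fixed small $\varsigma$ we obtain $E_S\ge c$.

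\emph{Step 2: loss of that energy.}
Set $T_0=1+4/\varsigma$. By Lemma~\ref{lem:breaking}, all particles in $S$ die by time $T_0$. Since $|A|\le C$, each of them has $|z|^2\ge e^{-CT_0}|z(1)|^2$ just before its death. Thus $\mathscr D(T_0)\ge ce^{-CT_0}$, and \eqref{eq:loss} follows for small $\delta$.

\emph{Step 3: iteration.}
Let $\lambda\ge\lambda_0\ge\delta^{-1}\sup\|w\|_{C^2}$. By \eqref{eq:scaling} and \eqref{eq:loss}, a norm at most $\lambda$ drops to at most $(1-c_1)\lambda$ in time $T_0/\lambda$, without exceeding $2\lambda$. Sum these times over the levels $\lambda_0(1-c_1)^{-j}$. Every solution reaches the level $\lambda_0$ within time $C/\lambda_0$ and then stays below $2\lambda_0$. This gives the first estimate. The second follows from the first and \eqref{eq:riccati} on $[t/2,t]$.
\end{proof}

We shall also need the effect of a short, strong force.

\begin{lemma}[Fast kicks]\label{lem:kick}
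Let $\phi$ be smooth with mean zero. Suppose that $k=\phi/\tau$ and $\|w\|_{C^2}\le\tau$ on $[0,\tau]$. As $\tau\to0$, uniformly for $t\le\tau$, $x\in\T$, and $u_0$ bounded in $H^1$,
\[
Y_{0,t}x=x+O(\tau),\qquad
v(\tau,Y_{0,\tau}x)=u_0(x)+\phi(x)+O(\tau),
\]
\[
M_{0,t}(x)=\begin{pmatrix}1&0\\ t\phi'(x)/\tau&1\end{pmatrix}+O(\tau).
\]
If $u_0^n\to u_0$ in $H^1$ and $\tau_n\to0$, the corresponding solutions satisfy $u^n(\tau_n)\to u_0+\phi$ in $H^1$.
\end{lemma}
\begin{proof}
The energy stays bounded by \eqref{eq:energy}. Hence $\dot y=O(1)$, $\dot V=\phi(x)/\tau+O(1)$, and $\Theta=\phi'(x)/\tau+O(1)$. This gives the expansions. For the last assertion, start from the canonical states. Pass to a subsequence along which $z^n(0)$ converges almost everywhere with an $L^2$ majorant. Almost every label is then alive at time $\tau_n$ for large $n$. Dominated convergence and \eqref{eq:d} complete the proof.
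\end{proof}

\section{Invariant measures and the energy balance}\label{sec:invariant}
By Theorem~\ref{thm:wp}, \eqref{eq:main} defines a Markov process on the Polish space $H_{\bar u}$. The scaling \eqref{eq:scaling} replaces $(\eta,\bar u)$ by $(\lambda^{3/2}\eta,\lambda\bar u)$. We therefore take $\eta=1$ unless $\eta$ is displayed. Constants may now depend on $\bar u$ and $(b_j)$.

Let $(\cF_t)$ be a filtration to which $u$ is adapted and for which $W$ is a Wiener process. Our default splitting is
\[
w(t)=k(t)=\int_{-\infty}^te^{-(t-r)}\dd W(r),
\]
and we put
\[
K(t)=2+\sup_{|r-t|\le3}\bigl(\|u(r)\|_{H^1}+\|w(r)\|_{C^4}\bigr).
\]
By Theorem~\ref{thm:bound}, each moment of $K(t)$ is bounded uniformly in $u_0$ and $t\ge4$. Also $\|A(t,\cdot)\|_{H^1}\le CK(t)^2$. Since all $b_j$ are nonzero, $W$ has positive probability of lying in any $C([0,T];C^4)$-neighborhood of a continuous mean-zero path starting at zero.

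\subsection{Coalescence and compactness}
The noise eventually makes any prescribed particle break.

\begin{lemma}[Exponential coalescence]\label{lem:coalescence}
For $\cF_s$-measurable points $x,x'\in\T$ and $t\ge s$,
\[
\PP\bigl(x\in\Sigma_{s,t}\ \text{or}\ Y_{s,t}x\ne Y_{s,t}x'\bigm|\cF_s\bigr)\le Ce^{-c(t-s)},
\]
uniformly in the initial data.
\end{lemma}
\begin{proof}
By \eqref{eq:nested} and the Markov property, it suffices to bound the probability away from $1$ for one fixed value of $t-s$.

Choose three proper closed arcs such that any two points lie in one of them. For each of these arcs $I$, choose a smooth mean-zero $\phi_I$ with $\|\phi_I\|_{H^1}\le1$ and $\phi_I'\le-|\phi_I|-2\varsigma$ on $I$, for some $\varsigma>0$. An odd extension of a small multiple of $-\sinh$, centered on $I$, has these properties.

By Theorem~\ref{thm:bound} and \eqref{eq:slopes}, there is $R$ such that the following holds with conditional probability at least $1/2$. We have $\|u(s+1)\|_{H^1}\le R$, and every solution of \eqref{eq:riccati} that is finite on $(s,s+1]$ has $p+w_x\le R$ at time $s+1$. Select an arc $I$ containing the positions of the two characteristics at that time. Restart and rescale by \eqref{eq:scaling}, so that $R$ is replaced by a number much smaller than $\varsigma$.

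With probability bounded below, the rescaled noise first performs the kick $\phi_I$ of Lemma~\ref{lem:kick}, for a fixed small $\tau$, and then stays almost constant for a time $1+4/\varsigma$. Consider the above Riccati solutions along characteristics through $I$. By comparison and Lemma~\ref{lem:kick}, those that survive the kick satisfy the hypothesis of Lemma~\ref{lem:breaking}. Hence all of them blow up. It follows that $x\notin\Sigma_{s,t}$. It also follows that almost all particles in $I$ die, so $I$ collapses to a point.
\end{proof}

Because few particles survive, oscillations of the initial slope are forgotten.

\begin{lemma}[Asymptotic compactness]\label{lem:compact}
For every $\delta>0$ there is a compact $\cK\subset H_{\bar u}$ such that, for every open $O\supset\cK$,
\[
\liminf_{t\to\infty}\ \inf_{u_0}\int_t^{t+1}\cP_r(u_0,O)\dd r\ge1-\delta .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: no concentration.}
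On $[t,t+1]$ we have $v_x\le CK(t)$. If $R\ge CK(t)$, then \eqref{eq:riccati} shows that a particle spends time at most $8/R$ with slope below $-R$. Consequently,
\begin{equation}\label{eq:ui}
\int_t^{t+1}\int_{\{|v_x|>R\}}v_x^2\dd x\dd r\le R^{-1}e^{K(t)^C}.
\end{equation}

\emph{Step 2: no oscillation.}
Fix $n$, let $s=r-n\ge4$, and put $R_s=CK(s)\ge v_x(s)$. Along the characteristic from $(s,x)$, compare the solutions of $\dot z=Az$ with initial values $(1,v_x(s,x))$ and $(1,R_s)$. Denote their first components by $f,\tilde f$ and their slopes by $p,\tilde p$. While the first is alive, $\tilde p\ge p$ and $\tilde f\ge f$. Their Wronskian $f\tilde f(\tilde p-p)$ is constant. Regard $\tilde p(r)$ as a function of the position at time $r$. Since the Jacobian is $f^2$,
\[
\int_\T|\tilde p(r)-v_x(r)|\dd x\le\int_{\Sigma_{s,r}}\bigl(R_s-v_x(s,x)\bigr)\dd x .
\]
By Lemma~\ref{lem:coalescence}, the expectation is at most $Ce^{-cn}$. Composition with a monotone map does not increase total variation. The angle equation therefore bounds the variation of $\arctan\tilde p(r)$ in terms of $n$ and $\sup_{[s,r]}K$. Thus, with high probability, $\arctan v_x(r)$ is close in $L^1$ to a fixed ball of $BV$.

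\emph{Step 3: conclusion.}
The truncation of $v_x$ at $\pm R$ is a bounded Lipschitz function of $\arctan v_x$. Choose first $R$ in \eqref{eq:ui} and then $n$, and recall that the law of $w(r)$ is fixed. For $\delta_i=2^{-i}\delta$, $i\ge1$, we obtain compact sets $\cK_i\subset H_{\bar u}$ with
\[
\sup_{u_0}\int_t^{t+1}\PP\bigl(\dist(u(r),\cK_i)>\delta_i\bigr)\dd r\le\delta_i
\]
for all large $t$. The set $\cK=\bigcap_i\{\dist(\cdot,\cK_i)\le\delta_i\}$ is compact. A sequence whose $n$th term lies in the first $n$ of these sets is precompact. Hence each neighborhood of $\cK$ contains a finite subintersection, and the lemma follows.
\end{proof}

\subsection{Invariant measures}
We can now construct stationary solutions and identify their energy sink.

\begin{theorem}[Existence, tails, and energy balance]\label{thm:invariant}
For all $\eta>0$ and $\bar u\in\R$ there is an invariant probability on $H_{\bar u}$. Every such probability $\mu$ satisfies
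\begin{equation}\label{eq:tail}
\mu\bigl\{\|u\|_{H^1}>C(|\bar u|+\eta^{2/3}R)\bigr\}\le Ce^{-cR^3},\qquad R>0,
\end{equation}
with constants independent of $\eta$ and $\bar u$. The corresponding stationary solution satisfies $\E\,\mathscr D(t)=\eta^2q_Wt$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:compact}, the averages $T^{-1}\int_0^T\cP_t(u_0,\cdot)\dd t$ have a weak limit point $\mu$. Solutions depend continuously on the data in $L^1(0,T;H^1)$, so the resolvent $\int_0^\infty e^{-t}\cP_t\dd t$ is Feller. Hence it preserves $\mu$. It follows that $\mu\cP_t=e^t\int_t^\infty e^{-r}\mu\cP_r\dd r$. Testing and differentiating in $t$ shows that $\mu\cP_t$ is constant.

For \eqref{eq:tail}, apply Theorem~\ref{thm:bound} with $w=\eta W$ and $t=\eta^{-2/3}/R$. The variable $\sup_{[0,t]}\|\eta W\|_{C^2}$ has the law of $\eta^{2/3}R^{-1/2}\sup_{[0,1]}\|W\|_{C^2}$. Fernique's theorem gives the estimate.

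In this splitting $v$ is locally Lipschitz in time with values in $L^2$. Apply It\^o's formula to $2\ip{v}{w}_{H^1}+\|w\|_{H^1}^2$ and add \eqref{eq:energy}. The terms containing $F(u)$ cancel, leaving
\[
\|u(t)\|_{H^1}^2+\mathscr D(t)=\|u_0\|_{H^1}^2+2\eta\int_0^t\ip{u}{\dd W}_{H^1}+\eta^2q_Wt .
\]
Now take expectations.
\end{proof}

\section{Structure of stationary solutions}\label{sec:structure}
Fix an invariant probability $\mu$, and let $u$ be the corresponding stationary solution on the whole time axis. We call a random object \emph{covariant} if it is a function of $(u,w)$ that commutes with integer time shifts. The symbol $\kappa(t)\ge1$ denotes a finite covariant quantity, which may increase from line to line.

For $v\in H^1$ put $\ell=\int_\T(1+v_x^2)\dd x$. A state representing $v$ is \emph{normalized} if $m\equiv\ell$. Such a state $\bar X$ is unique up to a translation of the labels. Every state can be written as
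\begin{equation}\label{eq:normalized}
X=\bar X\circ\sigma,\qquad \sigma(\xi)=\ell^{-1}\int_0^\xi m\dd\xi' .
\end{equation}
We call $v$ \emph{regular} if the angle $\bar\alpha$ of its normalized state is absolutely continuous on $\R/\Z$. This permits points where $v_x=-\infty$.

\begin{theorem}[Hyperbolicity and regularity]\label{thm:structure}
Almost surely there are covariant characteristics $\ga$ and $\gr$, defined for all times, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item The sets $I_{s,t}=\{x:Y_{s,t}x\ne\ga(t)\}$ are open arcs that decrease to $\{\gr(s)\}$ as $t\to\infty$. For $\cF_s$-measurable $x$,
\begin{equation}\label{eq:arc}
\PP(x\in I_{s,t}\mid\cF_s)\le Ce^{-4c_0(t-s)}
\end{equation}
with a constant $c_0>0$.
\item For every $t$, the function $v(t)$ is regular and is $C^1$ near $\gr(t)$. The time average of $u_x(t,\gr(t))$ has a positive limit.
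\item For each integer $T$ there are covariant integer times $T_2\le T_1<T$ such that the following holds for $s\le T_2$. The arc $J_s=I_{s,T_1}$ contains $\Sigma_{s,T}$, and $v_x(s)$ is absolutely continuous on $J_s$. Writing $v_x(s,x)=-\cot\alpha(x)$, we have, for all $x\in J_s$,
\begin{gather}
\kappa(T)^{-1}\le\Phi^x_{s,T_2}(\alpha(x))\le\pi-\kappa(T)^{-1},\label{eq:cone}\\
|M_{s,T_2}(x)|\le\kappa(s)\kappa(T)\,|M_{s,T_2}(x)\ee(\alpha(x))|.\label{eq:domination}
\end{gather}
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: the two characteristics.}
By Lemma~\ref{lem:coalescence} and Borel--Cantelli, $Y_{-n,t}0$ is independent of $n$ for large $n$. Denote its value by $\ga(t)$. This is an adapted characteristic, and \eqref{eq:arc} follows from Lemma~\ref{lem:coalescence} with $x'=\ga(s)$. In particular $\E|I_{s,t}|\le Ce^{-4c_0(t-s)}$, so the arcs shrink to at most one point.

By the same lemma, for every integer $j$ we have $\ga(j)\notin\Sigma_{j,t}$ for large $t$. By \eqref{eq:nested},
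\begin{equation}\label{eq:inclusion}
\ga(j)\notin\Sigma_{j,t}\quad\Longrightarrow\quad\Sigma_{s,t}\subset I_{s,j}\qquad(s\le j\le t).
\end{equation}
Hence the nonempty compact sets $\Sigma_{s,t}$ decrease to a single point $\gr(s)$, which lies in every $I_{s,t}$. By \eqref{eq:nested}, $\gr$ is a characteristic. This proves (a).

\emph{Step 2: a frame along $\gr$.}
The solution of \eqref{eq:riccati} along $\gr$ that starts from $+\infty$ at time $s$ never blows up. As $s\to-\infty$, these solutions decrease to a covariant solution $p_*$, with $|p_*|\le CK$ by \eqref{eq:slopes}. It is the largest solution defined for all negative times. Put
\[
f_*(t)=\exp\Bigl(\frac12\int_0^t\bigl(p_*(r)+w_x(r,\gr(r))\bigr)\dd r\Bigr).
\]
By Birkhoff's theorem, $t^{-1}\log f_*(t)$ tends to a shift-invariant random variable $\lambda$ as $t\to\pm\infty$.

For a solution $z=(f,g)$ of $\dot z=Az$ along any characteristic, set
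$\qq=(a,b)=f_*^{-1}(f,g-p_*f)$.
Along $\gr$ we have $\dot a=b/2$, and $f_*^2b$ is constant. The propagator for $\qq$ along $\gr$ is therefore
\[
\mathcal N(t,s)=\begin{pmatrix}1&\frac12\int_s^tf_*(s)^2f_*(r)^{-2}\dd r\\[2pt] 0&f_*(s)^2f_*(t)^{-2}\end{pmatrix}.
\]
Along another characteristic $y$,
\begin{equation}\label{eq:duhamel}
\qq(t)=\mathcal N(t,s)\qq(s)+\int_s^t\mathcal N(t,r)\mathcal E_y(r)\qq(r)\dd r,
\end{equation}
where $\mathcal E_y(r)$ is the conjugate of $A(r,y(r))-A(r,\gr(r))$ by $\bigl(\begin{smallmatrix}1&0\\p_*&1\end{smallmatrix}\bigr)$. If $y(r)\in I_{r,j}$, then
\begin{equation}\label{eq:beta}
|\mathcal E_y(r)|\le CK(r)^2\int_{I_{r,j}}|A_x|\dd x\le\beta_j(r):=CK(r)^4|I_{r,j}|^{1/2}.
\end{equation}
Taking expectations shows that, for some $c>0$ and all integers $j$,
\begin{equation}\label{eq:beta-int}
\int_{-\infty}^je^{c(j-r)}\beta_j(r)\dd r<\infty\quad\text{almost surely}.
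\end{equation}

\emph{Step 3: the exponent is positive.}
If $\lambda<0$, then $a=\frac12\int_{-\infty}^tf_*^{-2}$ and $b=f_*^{-2}$ define a solution along $\gr$. Its slope $p_*+b/a$ is finite for all times and exceeds $p_*$, which is impossible.

If $\lambda=0$, then $\sup_{r\le t\le0}|\mathcal N(t,r)|=e^{o(|r|)}$. Also $K(r)=e^{o(|r|)}$. Gronwall's lemma in \eqref{eq:duhamel}, together with \eqref{eq:beta-int}, gives $\sup_{x\in I_{s,0}}|M_{s,0}(x)|=e^{o(|s|)}$ as $s\to-\infty$. The complement of $I_{s,0}$ is mapped to a point, and the surviving particles have $|v_x(s)|\le CK(s)$. Therefore
\[
L=\int_{I_{s,0}}\partial_xY_{s,0}\dd x\le e^{o(|s|)}|I_{s,0}|.
\]
The right side tends to zero along the negative integers, a contradiction. Thus $\lambda>0$. Consequently $\mathfrak n(r)=\sup_{t\ge r}|\mathcal N(t,r)|$ is finite and covariant, and $\mathfrak n(r)=e^{o(|r|)}$ as $r\to-\infty$.

\emph{Step 4: identification of the slope.}
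Let $T_1$ be the largest integer below $T$ with $\ga(T_1)\notin\Sigma_{T_1,T}$. It exists by Lemma~\ref{lem:coalescence}, and \eqref{eq:inclusion} gives $\Sigma_{s,T}\subset J_s$. Let $T_2\le T_1$ be the largest integer with
\begin{equation}\label{eq:T2}
\int_{-\infty}^{T_2}\mathfrak n(r)\beta_{T_1}(r)\dd r\le\tfrac14 .
\end{equation}
Fix $s\le T_2$. Through each $x\in J_s$ choose a characteristic $y_x$ defined on $(-\infty,T_2]$. It lies in $J_r$ at each time $r$. By monotonicity, it is unique except for countably many $x$. By \eqref{eq:T2}, the equation
\begin{equation}\label{eq:volterra}
\qq_x(t)=(1,0)+\int_{-\infty}^t\mathcal N(t,r)\mathcal E_{y_x}(r)\qq_x(r)\dd r,\qquad t\le T_2,
\end{equation}
has a unique bounded solution, and $|\qq_x-(1,0)|\le1/3$. It defines a solution $Z_x$ of $\dot z=Az$ along $y_x$. The first component of $Z_x$ is at least $f_*/2$, and its slope is within $1$ of $p_*$. Denote this slope at time $s$ by $\pi_s(x)$.

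For $r<s$, consider the particles starting at $x'\in J_r$ with $z(r)=(1,v_x(r,x'))$ that are alive at time $s$. The Wronskian of each with the corresponding $Z_x$ is constant in time. Square this identity and integrate in $x'$, using $\dd x=f(s)^2\dd x'$. We obtain
\[
\tfrac14f_*(s)^2\int_{J_s}|v_x(s)-\pi_s|^2\dd x
\le\sup_x|Z_x(r)|^2\int_\T(1+v_x(r)^2)\dd x'\le CK(r)^4f_*(r)^2 .
\]
Letting $r\to-\infty$ gives $v_x(s)=\pi_s$ almost everywhere on $J_s$.

\emph{Step 5: proof of \textup{(c)}.}
By Step~4, $u(r)$ is Lipschitz on $J_r$ with constant $CK(r)$, for all $r\le T_2$. So $Y_{r,s}:J_r\to J_s$ is bi-Lipschitz. Subtracting two copies of \eqref{eq:volterra} gives $|\pi_s(x)-\pi_s(x')|\le\mathfrak m([x,x'])$, where
\[
\mathfrak m=C\int_{-\infty}^s\mathfrak n(r)K(r)^2\,(Y_{r,s})_\#\bigl(\mathbf 1_{J_r}|A_x(r)|\dd x\bigr)\dd r .
\]
This measure is finite by \eqref{eq:beta} and \eqref{eq:T2}, and it is absolutely continuous. Hence so is $\pi_s$.

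The particle starting at $(s,x)$ is a multiple of $Z_x$. This gives \eqref{eq:cone} and
\[
|M_{s,T_2}(x)\ee(\alpha(x))|\ge\frac{c\,f_*(T_2)}{K(s)f_*(s)} .
\]
On the other hand, \eqref{eq:duhamel} and \eqref{eq:T2} give
$|M_{s,T_2}(x)|\le C\mathfrak n(s)K(s)K(T_2)f_*(T_2)/f_*(s)$.
This proves \eqref{eq:domination}.

\emph{Step 6: proof of \textup{(b)}.}
Given $t$, take an integer $T\le t$ and $s\le T_2$. Label the particles by their position $x$ at time $s$. The function $\widehat\alpha(x)=\Phi^x_{s,t}(\alpha(x))$ is absolutely continuous on $J_s$. The set of labels alive at time $t$ is $\{\widehat\alpha>0\}$, and it lies in the compact subset $\Sigma_{s,t}$ of $J_s$. Thus $\widehat\alpha_+$, extended by zero, is absolutely continuous on $\T$. Its derivative vanishes almost everywhere outside the alive set. The measure $\dd\widehat\alpha_+$ is therefore absolutely continuous with respect to $m(t,x)\dd x$. By \eqref{eq:normalized}, this says that $v(t)$ is regular.

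Finally, the law of $T-T_2$ does not depend on $T$, so almost surely every $s$ satisfies $s\le T_2$ for some $T$. Then $v(s)$ is $C^1$ on $J_s$, and \eqref{eq:volterra} gives $v_x(s,\gr(s))=p_*(s)$. The time average in (b) tends to $2\lambda$.
\end{proof}

\section{Uniqueness and mixing}\label{sec:mixing}
We write $u_1$ for the stationary solution of Section~\ref{sec:structure}. The objects $K,\kappa,I_{s,t},J_s,T_1,T_2$ refer to $u_1$. We compare it with a second solution $u_2$ of the same mean, on which no regularity is imposed, and write $d(t)=d(v_1(t),v_2(t))$.

\subsection{Compactness of small perturbations}
Regularity of one of the two functions allows us to pass to normalized labels.

\begin{lemma}[Change of labels]\label{lem:relabel}
Let $X_1=\bar X_1\circ\sigma_1$ represent a regular function $v_1$, and define its angle on all labels by $\alpha_1=\bar\alpha_1\circ\sigma_1$. There is $\kappa$, depending only on $v_1$, with the following property. If $X_2$ represents $v_2$ and $D(X_1,X_2)\le\eps\le1/\kappa$, then $v_2$ has a normalized state $\bar X_2$ such that
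\begin{gather}
D(\bar X_1,\bar X_2)\le\kappa\eps,\qquad
\int_0^1(\bar y_2-\bar y_1)\bar f_1^2\dd\xi=0,\label{eq:gauge}\\
\bar\alpha_2-\bar\alpha_1=(\alpha_2-\alpha_1)\circ\iota+\rho\,\bar\alpha_1'+o(\eps)\quad\text{in }L^1 .\label{eq:expansion}
\end{gather}
Here $\|\rho\|_{BV}\le\kappa\eps$, and $\iota$ is a monotone map that pushes Lebesgue measure to $\ell_2^{-1}m_2\dd\xi$.
\end{lemma}
\begin{proof}
Define $\sigma_2$ by \eqref{eq:normalized}. Since $\ell_i\ge L$, \eqref{eq:polar} gives $|\ell_1-\ell_2|+\|\sigma_1-\sigma_2\|_{W^{1,1}}\le C\eps$. For $h=O(\eps)$, define $\bar X_2$ by $X_2=\bar X_2\circ(\sigma_2+h)$. Let $\iota$ be a generalized inverse of $\sigma_2+h$, and put $\rho=(\sigma_1-\sigma_2-h)\circ\iota$. Then $\|\rho\|_{BV}=O(\eps)$ and
\[
\bar\alpha_2(\xi)-\bar\alpha_1(\xi)=(\alpha_2-\alpha_1)(\iota(\xi))+\bar\alpha_1(\xi+\rho(\xi))-\bar\alpha_1(\xi).
\]
The remainder in \eqref{eq:expansion} has norm at most
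$\int_{|r|\le\|\rho\|_\infty}\|\bar\alpha_1'(\cdot+r)-\bar\alpha_1'\|_{L^1}\dd r=o(\eps)$.
The displayed identity also holds with $y$ or $V$ in place of $\alpha$, and $\bar y_1,\bar V_1$ are Lipschitz. With \eqref{eq:polar}, this gives $D(\bar X_1,\bar X_2)=O(\eps)$.

The integral in \eqref{eq:gauge} is $O(\eps)$ at $h=0$. Its derivative in $h$ is $-\int\bar f_2^2\bar f_1^2$, which tends to $-\int\bar f_1^4\le-L^2$ as $\eps,h\to0$. So it vanishes for some $h=O(\eps)$.
\end{proof}

We next describe the deformations that a force can produce. For mean-zero trigonometric polynomials $\zeta,\psi$, define
\begin{equation}\label{eq:phi}
\phi=\psi-\zeta w_x-G*(u_1\zeta_x)-\partial_xG*(2u_1\zeta-u_1\zeta_{xx}),\qquad
B=\begin{pmatrix}\zeta_x/2&0\\ \phi_x&-\zeta_x/2\end{pmatrix}.
\end{equation}
The functions $\phi$ and $\phi_x$ are continuous in $(t,x)$, and
\begin{equation}\label{eq:phi-mean}
\int_\T(\phi+v_1\zeta_x)\dd x=0 .
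\end{equation}
An equivalent formula is $\phi=\psi-\zeta w_x-u_1\zeta_x-\partial_xG*(2u_1\zeta+\zeta_x\partial_xu_1)$. Differentiating $\mathscr F$ with respect to the splitting therefore gives, at any state representing $v_1$,
\begin{equation}\label{eq:response}
\mathscr F(X;w+\eps\zeta,k+\eps\psi)=\mathscr F(X;w,k)+\eps(\zeta,\phi,B)\circ y+O(\eps^2).
\end{equation}
Enumerate the pairs with rational coefficients as $(\zeta_j,\psi_j)_{j\ge0}$, starting with $(0,0)$. At time $t$ set
\[
\mathcal T_j^\eps X=\bigl(y+\eps\zeta_j(y),\,V+\eps\phi_j(t,y),\,(\mathrm{Id}+\eps B_j(t,y))z\bigr),\qquad
d_j^\eps(t)=\inf D(\mathcal T_j^\eps X_1,X_2).
\]
The infimum is over states representing $v_1(t)$ and $v_2(t)$. It is upper semicontinuous in the data, and $d_0^\eps=d$.

The next proposition is the core of the proof. Up to one of finitely many deformations, the difference at time $t$ is controlled by the part of the initial difference that lies in the short arc $J_s$.

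\begin{proposition}[Squeezing]\label{prop:squeezing}
Fix a realization of $(u_1,w)$, an integer $T$, and times $s\le T_2$ and $t\in[T,T+1]$. Let $X_1$ be the Lagrangian solution for $u_1$ that is normalized at time $s$, with $y_1(s,0)=0$. There is a constant of the form $\Gamma=\kappa(s)\kappa(T)$ such that, for all $R,\theta>0$, there is $N$ with the following property.

Let $X_2$ be a Lagrangian solution with the same splitting and mean, normalized at time $s$. Suppose that, for some $\eps\le1/N$,
\begin{gather*}
D(X_1(s),X_2(s))+D(X_1(t),X_2(t))\le R\eps,\\
\int_{\{y_1(s,\xi)\in J_s\}}|z_2-z_1|(s)\dd\xi\le\theta\eps .
\end{gather*}
Then $\min_{j\le N}d_j^\eps(t)\le\Gamma\theta\eps$.
\end{proposition}
\begin{proof}
It suffices to take any sequence of such solutions with $\eps\to0$ and to find one index $j$ that works along a subsequence. The constants in $O(\cdot)$ may depend on all the fixed data. In contrast, $\Gamma$ always has the form $\kappa(s)\kappa(T)$ and is independent of $R$ and $\theta$.

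\emph{Step 1: the effect of the coefficients.}
Let $M_i(r,\xi)$ be the unstopped propagators from time $s$. By Lemma~\ref{lem:stability} and \eqref{eq:lipW},
$\int_s^t\|A(X_2)-A(X_1)\|_{W^{1,1}}\dd r=O(\eps)$.
Since $W^{1,1}$ is an algebra, $\|M_2-M_1\|_{W^{1,1}}=O(\eps)$ uniformly on $[s,t]$. Let $\widehat\alpha_1$ and $\widehat\alpha_3$ be the unstopped angles of $M_1z_1(s)$ and of $z_3:=M_2z_1(s)$. Regularity of $v_1(s)$ gives $z_1(s)\in W^{1,1}$, and $|z_1(s)|$ is a positive constant. Hence
\begin{equation}\label{eq:compact-part}
\|\widehat\alpha_3-\widehat\alpha_1\|_{W^{1,1}}=O(\eps).
\end{equation}

\emph{Step 2: the effect of the initial difference.}
On the compact set $\T\setminus J_s$, the function $\Phi^x_{s,t}(\pi)$ is continuous and negative. For small $\eps$, every label of $X_2$ alive at time $t$ therefore satisfies $y_1(s,\xi)\in J_s$. Fix such a label. Since $\det M_2=1$,
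\[
|z_2|\,|z_3|\,|\sin(\alpha_2-\widehat\alpha_3)|=|\det(z_1(s),z_2(s))|\le CK(s)|z_2-z_1|(s).
\]
At time $T_2$, \eqref{eq:cone} and \eqref{eq:compact-part} give $|\alpha_2-\widehat\alpha_3|\le\Gamma|\sin(\alpha_2-\widehat\alpha_3)|$. Both states are normalized at time $s$, so $|z_2(s)|/|z_1(s)|\to1$ uniformly. Thus \eqref{eq:domination} gives $|z_2(T_2)|\le\Gamma|z_3(T_2)|$. It follows that $m_2|\alpha_2-\widehat\alpha_3|\le\Gamma|z_2-z_1|(s)$ at time $T_2$.

The two angles solve the same equation. Between $T_2$ and $t$, the left side therefore grows by a factor at most $2\exp(C\int_{T_2}^{T+1}K^2)\le\kappa(T)$. We conclude that
\begin{equation}\label{eq:small-part}
\int_0^1m_2|\alpha_2-\widehat\alpha_3|\dd\xi\le\Gamma\theta\eps\qquad\text{at time }t .
\end{equation}

\emph{Step 3: a limiting direction.}
From now on everything is evaluated at time $t$. The continuous functions $(\widehat\alpha_1)_+$ and $\alpha_1=\bar\alpha_1\circ\sigma_1$ agree on the closure of the alive set of $X_1$. Both are constant on each complementary interval, so they agree everywhere. On $\{m_2>0\}$ write
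\[
\alpha_2-\alpha_1=\bigl[\alpha_2-(\widehat\alpha_3)_+\bigr]+\bigl[(\widehat\alpha_3)_+-(\widehat\alpha_1)_+\bigr].
\]
The first bracket is controlled by \eqref{eq:small-part}. The second is $O(\eps)$ everywhere. It equals $\widehat\alpha_3-\widehat\alpha_1$ outside a set $\{\widehat\alpha_1\le O(\eps)\}$. This set has $m_1\dd\xi$-measure $o(1)$. Since $\|m_2-m_1\|_{L^1}=O(\eps)$, it also has $m_2\dd\xi$-measure $o(1)$. Lemma~\ref{lem:relabel} now gives
\[
\bigl\|\bar\alpha_2-\bar\alpha_1-(\widehat\alpha_3-\widehat\alpha_1)\circ\iota-\rho\bar\alpha_1'\bigr\|_{L^1}\le\Gamma\theta\eps+o(\eps).
\]
The functions $\eps^{-1}(\widehat\alpha_3-\widehat\alpha_1)\circ\iota$ and $\eps^{-1}\rho$ are bounded in $BV$. By Helly's theorem they converge boundedly almost everywhere along a subsequence. We may assume that $(\ell_2-\ell_1)/\eps$ converges as well. Since $\bar z_i=\sqrt{\ell_i}\,\ee(\bar\alpha_i)$, there is $\mathbf h\in L^1(\R/\Z;\R^2)$ with
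\begin{equation}\label{eq:direction}
\|\bar z_2-\bar z_1-\eps\mathbf h\|_{L^1}\le\Gamma\theta\eps
\end{equation}
for small $\eps$ in the subsequence.

\emph{Step 4: approximation by a deformation.}
Consider the vectors $(a\bar f_1,\,b\bar f_1-a\bar g_1)$, where $a,b$ are trigonometric polynomials evaluated at $\bar y_1$. They are dense in $L^1$. Indeed, $\bar f_1>0$ almost everywhere, so bounded measurable coefficients give a dense set. These coefficients can be approximated in $L^1$ by trigonometric polynomials in $\bar y_1$, because $\bar y_1$ is a homeomorphism. We may thus take $\mathbf h$ of this form in \eqref{eq:direction}. By \eqref{eq:constraint},
\begin{equation}\label{eq:derivatives}
\|\partial_\xi(\bar y_2-\bar y_1)-2\eps a\bar f_1^2\|_{L^1}
+\|\partial_\xi(\bar V_2-\bar V_1)-\eps b\bar f_1^2\|_{L^1}\le\Gamma\theta\eps .
\end{equation}
Integration over a period shows that the means of $a$ and $b$ on $\T$ are at most $\Gamma\theta$ in absolute value. Subtracting these means preserves \eqref{eq:direction} and \eqref{eq:derivatives}, with a larger $\Gamma$.

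Let $\zeta$ be the mean-zero primitive of $2a$, and let $\phi$ be the primitive of $b$ that satisfies \eqref{eq:phi-mean}. By \eqref{eq:gauge} and \eqref{eq:derivatives},
$\|\bar y_2-\bar y_1-\eps\zeta(\bar y_1)\|_\infty\le\Gamma\theta\eps$.
Equality of the means of $v_1$ and $v_2$ reads
\[
\int(\bar V_2-\bar V_1)\bar f_1^2\dd\xi=-\int\bar V_2(\bar f_2^2-\bar f_1^2)\dd\xi .
\]
The right side is within $\Gamma\theta\eps$ of $-\eps\int v_1\zeta_x\dd x=\eps\int\phi\dd x$. Hence also
$\|\bar V_2-\bar V_1-\eps\phi(\bar y_1)\|_\infty\le\Gamma\theta\eps$.

By \eqref{eq:phi}, the pairs $(\zeta_j,\phi_j(t))$ approximate $(\zeta,\phi)$ arbitrarily well in $C^1\times C^1$. For a suitable fixed $j$ we obtain $D(\mathcal T_j^\eps\bar X_1,\bar X_2)\le\Gamma\theta\eps$.
\end{proof}

\subsection{Control and coupling}
Let $\chi$ be smooth and nonincreasing, equal to $1$ near $(-\infty,0]$ and to $0$ near $[1,\infty)$. Put $\chi_\tau(r)=\chi((r-t)/\tau)$. The additional force
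\begin{equation}\label{eq:control}
h=\eps(\ddot\chi_\tau\zeta_j+\dot\chi_\tau\psi_j)
\end{equation}
is designed to undo $\mathcal T_j^\eps$. We always take $j\le N$ and $\eps\le\tau^3$, with $\tau<1$ so small, depending on $N$, that $\|h\|_{C^4}\le1$.

\begin{lemma}[Removal of a deformation]\label{lem:control}
Let $t\in[T,T+1]$. Suppose that $u_2$ is driven by $\dd W+h\dd r$ and that $\|u_2(t)\|_{H^1}\le CK(T)$. For $\tau$ small depending on $N$,
\[
\int_{T+2}^{T+3}d(r)\dd r\le e^{K(T)^C}\bigl(d_j^\eps(t)+\eps\,\omega_{N,\tau}\bigr).
\]
The random variable $\omega_{N,\tau}$ is a function of $(u_1,w)$. It is at most $C_NK(T)^C$ and tends to zero almost surely as $\tau\to0$.
\end{lemma}
\begin{proof}
For $u_2$ use the splitting $(w+\eps\dot\chi_\tau\zeta_j,\,k+\eps\dot\chi_\tau\psi_j)$. It agrees with $(w,k)$ at time $t$ and after time $t+\tau$. Let $X_1,X_2$ be Lagrangian solutions starting from arbitrary states representing $v_1(t),v_2(t)$. Evaluate $\zeta_j,\phi_j,B_j$ at $(t,y_1(t,\xi))$, and set
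\[
\widetilde X(r)=\bigl(y_1+\eps\chi_\tau\zeta_j,\;V_1+\eps\chi_\tau\phi_j,\;Sz_1\bigr),\qquad S=\mathrm{Id}+\eps\chi_\tau B_j .
\]
This path starts at $\mathcal T_j^\eps X_1(t)$ and equals $X_1$ after time $t+\tau$. The matrix $S$ is lower triangular, with diagonal entries close to $1$. So $\widetilde X$ and $X_1$ have the same death times, and $D(\widetilde X,X_1)=O(\eps)$ at every time. The matrix of the path is
\[
\widetilde A=SA(X_1)S^{-1}+\dot SS^{-1}=A(X_1)+\eps\dot\chi_\tau B_j+O(\eps).
\]
Here $O(\eps)$ means at most $C_NK(T)^C\eps$. For small $\tau$, both $\widetilde X$ and $X_2$ are $K(T)^C$-bounded paths; for $X_2$ this follows from Theorem~\ref{thm:bound}. By \eqref{eq:lip} and \eqref{eq:response}, the residual of $\widetilde X$ in the new splitting is at most $\eps$ times
\[
C_NK(T)^C\tau+C\sup_{t\le r\le t+\tau}\bigl\|(\zeta_j,\phi_j,B_j)(r,y_1(r))-(\zeta_j,\phi_j,B_j)(t,y_1(t))\bigr\|_\infty .
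\]
Let $\omega_{N,\tau}$ be the supremum of this expression over $j\le N$ and $t\in[T,T+1]$. It does not depend on the labeling, and it tends to zero by uniform continuity. Apply Lemma~\ref{lem:stability} to $\widetilde X$ and $X_2$, and take the infimum over the initial states.
\end{proof}

We now define the coupling. Its parameters are a large even integer $T$, an integer $N$, a time $\tau$, and $\eps_*\le\min(\tau^3,1/N)$. Let $u_2(0)$ be a function of $u_1(0)$ and of an independent random variable. Since our estimates are integrated in time, we observe the solutions at random times. Let $\upsilon_n,\upsilon_n'$ be uniform on $[0,1]$ and independent of each other and of everything else. Put
\[
s_n=n(T+2)+\upsilon_n,\qquad t_n=n(T+2)+T+\upsilon_n',\qquad \eps_n=d(s_n).
\]
The block $[s_n,s_{n+1}]$ is \emph{active} if $\|u_2(0)-u_1(0)\|_{H^1}\le1$ and
\begin{equation}\label{eq:active}
\eps_i\le\eps_*e^{-c_0Ti/2}\qquad\text{for all }i\le n,
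\end{equation}
with $c_0$ from \eqref{eq:arc}. In an active block, choose the first $j\le N$ that minimizes $d_j^{\eps_n}(t_n)$. Apply to $u_2$ the force \eqref{eq:control} with $t=t_n$ and $\eps=\eps_n$. At all other times $u_2$ is driven by $W$ alone. Given the auxiliary variables, this force is adapted. If $\|u_2(0)-u_1(0)\|_{H^1}\le1$, Theorem~\ref{thm:bound} gives $\|u_2(r)\|_{H^1}\le CK(i)$ for $r\ge0$ and $|r-i|\le2$.

Let $\cG_n$ be generated by $u_2(0)$, the observation times up to $s_n$, and the history of $(u_1,w)$ up to $s_n$. If block $n$ is active and $\eps_n>0$, set
\[
Z_n=\bigl(c_0+T^{-1}\log(\eps_{n+1}/\eps_n)\bigr)_+ .
\]
Otherwise set $Z_n=0$. If $\eps_n=0$, the two solutions coincide from time $s_n$ on.

\begin{proposition}[Contraction on one block]\label{prop:block}
For every $\delta>0$ there are $T,N,\tau$ such that, for all sufficiently small $\eps_*$,
\[
\E[Z_n^2\mid\cG_n]\le\Psi_n .
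\]
Here $(\Psi_n)$ is a stationary sequence that does not depend on $u_2$, and $\E\Psi_n\le\delta$.
\end{proposition}
\begin{proof}
We describe the first block, assumed active; the others are its time shifts. Write $s=s_0$, $t=t_0$, and $\eps=\eps_0$. Put
\[
\Lambda=\sum_{i=0}^{T+3}K(i)^C,\qquad \Lambda'=K(T)^C .
\]
Then $\E\Lambda^4\le CT^4$ and $\E\Lambda'^2\le C$. The symbols $\Upsilon_i$ below denote nonnegative variables with $\E[\Upsilon_i\mid\cG_0]\le C$.

\emph{Step 1: bounds that always hold.}
Apply Lemma~\ref{lem:stability} on successive intervals, and then Lemma~\ref{lem:control}. Since $t$ and $s_1$ are uniformly distributed,
\begin{equation}\label{eq:always}
\min_{j\le N}d_j^\eps(t)\le d(t)\le e^\Lambda\Upsilon_1\eps,\qquad
\eps_1\le e^{\Lambda'}\Upsilon_2\Bigl(\min_{j\le N}d_j^\eps(t)+\eps\,\omega_{N,\tau}\Bigr).
\end{equation}

\emph{Step 2: the good event.}
Take $X_1$ as in Proposition~\ref{prop:squeezing}. Let $X_2(s)$ be a normalized state for $v_2(s)$ closest to $X_1(s)$, and write $D(r)=D(X_1(r),X_2(r))$. Lemma~\ref{lem:relabel} gives $D(s)\le\kappa(s)\eps$ if $\eps\le1/\kappa(s)$. By Lemma~\ref{lem:stability}, and by \eqref{eq:arc} applied to each label,
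\[
D(t)\le e^\Lambda\Upsilon_3D(s),\qquad
\int_{\{y_1(s,\xi)\in I_{s,T/2}\}}|z_2-z_1|(s)\dd\xi\le e^{-2c_0T}\Upsilon_4D(s).
\]
The event $\mathcal B=\{\Upsilon_3+\Upsilon_4>T\}$ has conditional probability at most $C/T$.

Let $\mathcal A$ be the event on which $T_2\ge T/2$, $\Gamma=\kappa(s)\kappa(T)\le T$, and $N$ has the property in Proposition~\ref{prop:squeezing} for
\[
R=T+T^2e^\Lambda,\qquad \theta=T^2e^{-2c_0T}.
\]
This event depends only on $(u_1,w,s,t)$. It is defined by quantifying Borel conditions over Polish spaces, so it is universally measurable. The laws of $\kappa(s)$, $\kappa(T)$, and $T-T_2$ do not depend on $T$. Hence $\PP(\mathcal A)\to1$ if we let first $N\to\infty$ and then $T\to\infty$. On $\mathcal A$ we have $J_s\subset I_{s,T/2}$. For large $T$ and $\eps_*\le1/T$, Proposition~\ref{prop:squeezing} gives
\begin{equation}\label{eq:good}
\min_{j\le N}d_j^\eps(t)\le T^3e^{-2c_0T}\eps\le e^{-c_0T}\eps\qquad\text{on }\mathcal A\setminus\mathcal B .
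\end{equation}

\emph{Step 3: choice of the parameters.}
Combining \eqref{eq:always} and \eqref{eq:good},
\[
TZ_0\le\Lambda'+\log_+\Upsilon_1+\log_+\Upsilon_2+\log(1+e^{c_0T}\omega_{N,\tau})+(c_0T+\Lambda)\mathbf 1_{\mathcal A^c\cup\mathcal B}.
\]
Square, condition on $\cG_0$, and use Cauchy--Schwarz on $\mathcal B$. We may take
\begin{align*}
\Psi_0={}&CT^{-2}\,\E\bigl[\Lambda'^2+\log^2(1+e^{c_0T}\omega_{N,\tau})+(T+\Lambda)^2\mathbf 1_{\mathcal A^c}\bigm|\cG_0\bigr]\\
&+CT^{-5/2}\,\E\bigl[(T+\Lambda)^4\bigm|\cG_0\bigr]^{1/2}.
\end{align*}
These conditional expectations depend only on $s$ and the history of $(u_1,w)$ up to $s$. Their shifts therefore form a stationary sequence. Finally,
\[
\E\Psi_0\le C\bigl(T^{-1/2}+\PP(\mathcal A^c)^{1/2}+\E\log^2(1+e^{c_0T}\omega_{N,\tau})\bigr).
\]
Choose $T$, then $N$, and then $\tau$, using dominated convergence for the last term.
\end{proof}

\subsection{Convergence to the invariant measure}
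Let $\mathcal U(\delta')$ be the set of probabilities on $H_{\bar u}$ that admit a coupling with $\mu$ in which the $H^1$ distance exceeds $\delta'$ with probability at most $\delta'$. The coupling shows that such laws remain near $\mu$ for large times.

\begin{proposition}[Stability of the invariant measure]\label{prop:stable}
For every $\delta>0$ there is $\delta'>0$ such that
\[
\limsup_{t\to\infty}\ \sup_{\nu\in\mathcal U(\delta')}d_{\mathrm{BL}}(\nu\cP_t,\mu)\le\delta .
\]
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:block} with $\delta^2$ in place of $\delta$, where $\delta<1$. Let $u_2(0)$ have law $\nu\in\mathcal U(\delta')$, coupled with $u_1(0)$ as in the definition. All estimates below are uniform in $\nu$.

\emph{Step 1: all blocks are active with high probability.}
By the maximal ergodic inequality,
\[
\PP\Bigl(\sup_n\frac1n\sum_{i<n}\Psi_i^{1/2}>\frac{c_0}4\Bigr)\le C\delta .
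\]
By the H\'ajek--R\'enyi--Chow inequality for martingales,
\[
\PP\Bigl(\sup_n\frac1n\Bigl|\sum_{i<n}\bigl(Z_i-\E[Z_i\mid\cG_i]\bigr)\Bigr|>\frac{c_0}4\Bigr)\le C\sum_{i\ge0}\frac{\E Z_i^2}{(i+1)^2}\le C\delta^2 .
\]
Outside these two events, $\sum_{i<n}Z_i\le c_0n/2$ for all $n$. If the first block is active, induction then gives \eqref{eq:active} for all $n$. For any fixed $\eps_*$, Lemma~\ref{lem:stability} and \eqref{eq:d} show that the first block is active with probability at least $1-\delta$ when $\delta'$ is small. Thus the event $\mathcal S$ that all blocks are active has probability at least $1-C\delta$.

\emph{Step 2: the cost of the control.}
The total additional force $h$ takes values in a fixed finite-dimensional space of forced modes. By \eqref{eq:active}, almost surely,
\[
\int_0^\infty\sum_jb_j^{-2}\ip{h}{e_j}_{H^1}^2\dd r\le C_{N,\tau}\eps_*^2 .
\]
Apply Girsanov's theorem and Pinsker's inequality, conditionally on $\cF_0$ and the auxiliary variables. For every $t$, the law of $u_2(t)$ is within $C_{N,\tau}\eps_*$ of $\nu\cP_t$ in total variation. We choose $\eps_*$ so that this is at most $\delta$, and then choose $\delta'$ as in Step~1.

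\emph{Step 3: convergence at deterministic times.}
Treat $h$ as a residual in Lemma~\ref{lem:stability}. On an active block, $\int_{s_n}^{s_{n+1}}d(r)\dd r$ is at most $\eps_n$ times a stationary random factor. Hence $\mathbf 1_{\mathcal S}\int_{t-1}^{t+1}d(r)\dd r\to0$ in probability. The functions $v_i=u_i-w$ are Lipschitz in time with values in $L^2$, with constant $K(t)^C$ near $t$. By \eqref{eq:d}, $\mathbf 1_{\mathcal S}\|v_2(t)-v_1(t)\|_{L^2}\to0$ in probability.

Put $E_i=\|v_i\|_{H^1}^2$. By \eqref{eq:energy}, $E_2(r)-K(t)^Cr$ is nonincreasing for $|r-t|\le1$ on $\mathcal S$. Averaging on each side of $t$ gives, for $0<a<1$,
\[
|E_2(t)-E_1(t)|\le K(t)^Ca+\frac1a\int_{t-a}^{t+a}\bigl(K(t)^Cd(r)+|E_1(r)-E_1(t)|\bigr)\dd r .
\]
The process $E_1$ is measurable, stationary, and integrable, so it is continuous in $L^1(\PP)$. Let $t\to\infty$ and then $a\to0$. We obtain $\mathbf 1_{\mathcal S}|E_2(t)-E_1(t)|\to0$ in probability. Now
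\[
\|v_2-v_1\|_{H^1}^2=E_2-E_1-2\ip{v_2-v_1}{v_1}_{H^1}.
\]
The law of $v_1(t)$ is fixed, so its high Fourier modes are uniformly small in probability. The $L^2$ convergence therefore makes the last term tend to zero on $\mathcal S$. Hence $\mathbf 1_{\mathcal S}\|u_2(t)-u_1(t)\|_{H^1}\to0$ in probability. Together with Steps~1 and~2, this bounds the upper limit by $C\delta$, which suffices.
\end{proof}

It remains to show that a fixed fraction of any law enters $\mathcal U(\delta')$ within a bounded time.

\begin{theorem}[Unique ergodicity and uniform mixing]\label{thm:mixing}
Under Assumption~\ref{ass:noise}, for all $L>0$, $\eta>0$, and $\bar u\in\R$, the dissipative dynamics of \eqref{eq:main} have exactly one invariant probability $\mu_{\eta,\bar u}$ on $H_{\bar u}$. It satisfies \eqref{eq:mixing}.
\end{theorem}
\begin{proof}
By scaling, take $\eta=1$. Let $\mu$ be an invariant probability from Theorem~\ref{thm:invariant}. Fix $\delta>0$, and let $\delta'$ be given by Proposition~\ref{prop:stable}. Choose open balls $O_1,\dots,O_m$ in $H_{\bar u}$, of diameter at most $\delta'$, whose union has $\mu$-measure at least $1-\delta'$.

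Let $\cK$ be the compact set of Lemma~\ref{lem:compact} with error $1/4$. For each $u_0\in\cK$ and each $i$, there is a smooth mean-zero $\phi$ with $u_0+\phi\in O_i$. By Lemma~\ref{lem:kick}, every sufficiently fast kick by $\phi$ sends a fixed neighborhood of $u_0$ into $O_i$. Compactness reduces this to finitely many kicks of a common duration $\tau$, each of which has positive probability. So there are an open $O\supset\cK$ and $\rho>0$ with $\cP_\tau(u,O_i)\ge2\rho$ for all $u\in O$ and all $i$.

By Lemma~\ref{lem:compact}, there is $t_*$ such that every initial law $\nu$ admits a time $r\le t_*$ with $\nu\cP_r(O_i)\ge\rho$ for all $i$. Average the conditional laws $\nu\cP_r(\,\cdot\mid O_i)$, with weights proportional to $\mu(O_i\setminus\bigcup_{l<i}O_l)$. This gives $\nu'\in\mathcal U(\delta')$ with $\nu\cP_r\ge\rho\nu'$. Apply the same argument to the normalized remainder, and repeat. For $t\ge nt_*$ we obtain
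\[
\nu\cP_t=\sum_{i=0}^{n-1}\rho(1-\rho)^i\,\nu_i\cP_{t-r_i}+(1-\rho)^n\widetilde\nu,
\]
where $\nu_i\in\mathcal U(\delta')$, $r_i\le nt_*$, and $\widetilde\nu$ is a probability. Hence
\[
\limsup_{t\to\infty}\ \sup_\nu d_{\mathrm{BL}}(\nu\cP_t,\mu)\le\delta+2(1-\rho)^n .
\]
Let $n\to\infty$ and then $\delta\to0$. This proves \eqref{eq:mixing}. Taking $\nu$ invariant proves uniqueness.
\end{proof}

Uniqueness turns the scaling symmetry into an identity between stationary laws.

\begin{corollary}[Exact stationary scaling]\label{cor:scaling}
The measure $\mu_{\eta,\bar u}$ is the image of $\mu_{1,\eta^{-2/3}\bar u}$ under $u\mapsto\eta^{2/3}u$. In particular, for every $r>0$,
\[
\int\|u\|_{H^1}^r\,\mu_{\eta,0}(\dd u)=C_r\,\eta^{2r/3},
\]
where $C_r\in(0,\infty)$ does not depend on $\eta$.
\end{corollary}
\begin{proof}
By \eqref{eq:scaling} with $\lambda=\eta^{2/3}$, the image measure is invariant for amplitude $\eta$ and mean $\bar u$. Theorem~\ref{thm:mixing} identifies it. The moments are finite by \eqref{eq:tail}. They are positive because $u\equiv0$ does not solve \eqref{eq:main}.
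\end{proof}

\begin{thebibliography}{99}

\bibitem{APT} D. Alonso-Or\'an, P. H. C. Pang, and H. Tang, \emph{Damping-diffusion-noise interactions in the stochastic Camassa--Holm equation}, arXiv:2410.07649.

\bibitem{BK} A. Boritchev and K. Khanin, \emph{On the hyperbolicity of minimizers for 1D random Lagrangian systems}, Nonlinearity \textbf{26} (2013), 65--80.

\bibitem{Brandolese} L. Brandolese, \emph{Local-in-space criteria for blowup in shallow water and dispersive rod equations}, Comm. Math. Phys. \textbf{330} (2014), 401--414.

\bibitem{BC} A. Bressan and A. Constantin, \emph{Global dissipative solutions of the Camassa--Holm equation}, Anal. Appl. \textbf{5} (2007), 1--27.

\bibitem{CH} R. Camassa and D. D. Holm, \emph{An integrable shallow water equation with peaked solitons}, Phys. Rev. Lett. \textbf{71} (1993), 1661--1664.

\bibitem{CG} Y. Chen and H. Gao, \emph{Invariant measures and uniform small-forcing limits for radially stabilized Hamiltonian transport equations}, arXiv:2611.39163.

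\bibitem{CGG} Y. Chen, H. Gao, and B. Guo, \emph{Well-posedness for stochastic Camassa--Holm equation}, J. Differential Equations \textbf{253} (2012), 2353--2379.

\bibitem{CXZ} Yuxuan Chen, S. Xiang, and Z. Zhang, \emph{Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise}, arXiv:2604.05911.

\bibitem{DV} A. Debussche and J. Vovelle, \emph{Invariant measure of scalar first-order conservation laws with stochastic forcing}, Probab. Theory Related Fields \textbf{163} (2015), 575--611.

\bibitem{EKMS} W. E, K. Khanin, A. Mazel, and Ya. Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. (2) \textbf{151} (2000), 877--960.

\bibitem{GHKP} L. Galimberti, H. Holden, K. H. Karlsen, and P. H. C. Pang, \emph{Global existence of dissipative solutions to the Camassa--Holm equation with transport noise}, arXiv:2211.07046.

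\bibitem{Grunert} K. Grunert, \emph{Uniqueness of dissipative solutions for the Camassa--Holm equation}, arXiv:2311.15344.

\bibitem{GHR} K. Grunert, H. Holden, and X. Raynaud, \emph{Lipschitz metric for the periodic Camassa--Holm equation}, J. Differential Equations \textbf{250} (2011), 1460--1492.

\bibitem{HMS} M. Hairer, J. C. Mattingly, and M. Scheutzow, \emph{Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations}, Probab. Theory Related Fields \textbf{149} (2011), 223--259.

\bibitem{HR} H. Holden and X. Raynaud, \emph{Dissipative solutions for the Camassa--Holm equation}, Discrete Contin. Dyn. Syst. \textbf{24} (2009), 1047--1112.

\bibitem{Jamroz} G. Jamr\'oz, \emph{On uniqueness of dissipative solutions of the Camassa--Holm equation}, arXiv:1611.00333.

\bibitem{KS} S. Kuksin and A. Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

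\bibitem{LS} A. Lasota and T. Szarek, \emph{Lower bound technique in the theory of a stochastic differential equation}, J. Differential Equations \textbf{231} (2006), 513--533.

\bibitem{Lee} J. M. Lee, \emph{Geometric approach on the global conservative solutions of the Camassa--Holm equation}, J. Geom. Phys. \textbf{142} (2019), 137--150.

\bibitem{Lenells} J. Lenells, \emph{The Hunter--Saxton equation describes the geodesic flow on a sphere}, J. Geom. Phys. \textbf{57} (2007), 2049--2064.

\bibitem{LYZ} W. Luo, Z. Yin, and P. Zheng, \emph{Invariant measure of the Camassa--Holm equation with linear multiplicative noise}, arXiv:2607.01611.

\bibitem{SSZ} L. Sun, Z. Sun, and L. Zhang, \emph{Wave breaking and structure-preserving fully discrete method for stochastic Camassa--Holm equation with additive noise}, arXiv:2609.32128.

\end{thebibliography}

\end{document}
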